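\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\title{Finite bases of identities for Leibniz and Lie algebras of associative type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\sym}{\mathfrak{S}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\as}{\operatorname{As}}
\newcommand{\lie}{\operatorname{Lie}}
\newcommand{\leib}{\operatorname{Leib}}
\newcommand{\prelie}{\operatorname{PreLie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}

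\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{rema}{Remark}
\newenvironment{proof}{\noindent{\sc Proof: }}{\hfill$\square$\medskip}

\begin{document}
\maketitle

\begin{abstract}
In characteristic zero, every finitely generated Leibniz or Lie algebra whose cocharacters lie in a hook has a finite basis of identities. This is the counterpart of Kemer's theorem on finitely generated associative algebras. We first show that such an algebra satisfies Capelli identities, and then prove a noetherian property for right modules over the Lie operad.
\end{abstract}

\section*{Introduction}

An algebra over an operad determines a quotient operad, obtained by imposing all the identities of the algebra. Specht's problem asks whether finitely many relations suffice to present this quotient.

In \cite{chapoton}, Chapoton arranges the classical operads and those of Loday in one diagram, and describes the new entries by generators and relations. At the centre of this diagram stands $\as$, all of whose quotients are finitely presented in characteristic zero, by a theorem of Kemer \cite{kemer}. The right-hand column contains the morphisms
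\begin{equation*}
\leib \twoheadrightarrow \lie \longrightarrow \prelie .
\end{equation*}
We study the quotients of these operads. For $\prelie$ the answer is negative, even for finite-dimensional algebras \cite{IU}. For $\lie$ it is negative in positive characteristic, by work of Vaughan-Lee and Drensky, and the question is open in characteristic zero \cite[Problem 8.9]{drensky26}. Krasilnikov \cite{kras} settled the case of a nilpotent derived algebra. Iltyakov \cite{iltyakov} settled that of a finitely generated Lie algebra whose adjoint operators generate an associative PI-algebra; see \cite[Theorem 2.19]{drensky20}.

An algebra is said to be \emph{of associative type} if the Young diagrams occurring in its operad lie in a hook, that is, if none of them contains a certain fixed rectangle; see \cite{mish}. By a theorem of Amitsur and Regev \cite{AR}, every associative PI-algebra has this property. The following result is therefore the analogue of Kemer's theorem for finitely generated algebras.

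\begin{theo}\label{main}
Over a field of characteristic zero, a finitely generated Leibniz algebra or Lie algebra of associative type satisfies the Capelli identities of some order and has a finite basis of identities. Every subvariety of the variety that it generates is also finitely based.
\end{theo}

No associative identity is assumed. For example, the semidirect product of the Heisenberg algebra and its module $k[t]$ is of associative type, although its adjoint operators act on $k[t]$ through the Weyl algebra. The proof also gives a finite basis for every Leibniz algebra whose Lie quotient is finite-dimensional, and for every representation, of any dimension, of a finite-dimensional Lie algebra. It does not settle Specht's problem for arbitrary Lie algebras.

\bigskip

We begin with the Capelli identities. We then state a noetherian property for right $\lie$-modules (Theorem \ref{noeth}) and prove it in two steps, one for nilpotent extensions and one for simple algebras. In both steps a submodule is compared with the module generated by its partial derivatives, and Euler's formula bounds the difference. Finite bases are then deduced by means of Lie algebra homology.

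The proof of Proposition \ref{capelli} adapts Kemer's argument for the Capelli identities of associative algebras \cite{BKR}. Proposition \ref{zub} and its use to adjoin traces are due in substance to Razmyslov \cite{razmyslov} and Zubrilin \cite{zubrilin}. Substitutions of Euler type, combined with the Artin--Rees lemma, occur in the work of Grishin, Shchigolev and Belov on T-spaces \cite{shchigolev,BKR}. Noetherian modules over Lie algebras of derivations are related to Specht's problem in \cite{FKK}.

\section{Capelli identities}

The ground field $k$ has characteristic zero. A sequence of $\sym_n$-modules $M(n)$ is identified with the functor $M(W)=\bigoplus_n M(n)\otimes_{\sym_n}W^{\otimes n}$. It has \emph{height at most $h$} if its Young diagrams have at most $h$ rows. Equivalently, every element alternating in $h+1$ variables is zero. It is \emph{bounded} if this holds for some $h$. Bounded functors are closed under subquotients, finite sums and tensor products. An algebra satisfies the Capelli identities of some order when its operad is bounded.

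We write $L(W)$ for the free Lie algebra and $U(W)$ for its enveloping algebra, which is the tensor algebra. The adjoint action is written $u\cdot w$. We use left Leibniz algebras \cite{loday}. The free one is $U(W)\otimes W$, with bracket $[a,b]=\pi(a)b$, where $\pi(u\otimes x)=u\cdot x$. A T-ideal is an ideal of the free algebra stable under substitutions.

We shall use Shirshov's height theorem \cite{BKR}: a finitely generated associative PI-algebra is spanned by the products of a bounded number of powers of elements of a finite set of nonempty words.

\subsection{Wreath products}

Let $A$ be a unital associative algebra and $A\wr\sym_r=A^{\otimes r}\rtimes\sym_r$. For $a\in A$, we write $a_i$ for $a$ placed in the $i$-th factor.

Fix $n\geq2$ and a nonzero element $e\in k[\sym_n]$. For $r\geq n$, let $\JJ_r(A)$ be the intersection of $A^{\otimes r}$ with the two-sided ideal generated by $e$ in $A\wr\sym_r$. This ideal is functorial in $A$, is stable under $\sym_r$, and contains $\JJ_n(A)\otimes A^{\otimes(r-n)}$.

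\begin{prop}\label{wreath}
There are a nonzero homogeneous commutative polynomial $p$ and a nonzero noncommutative polynomial $g$ with the following property. For every $A$, the ideal $\JJ_n(A)$ contains $p(a_1,\dots,a_n)$ for all $a\in A$, and $v^{\otimes n}$ for all values $v$ of $g$ in $A$.
\end{prop}
\begin{proof}
Take $A=k[a]$. We may assume that the identity has a nonzero coefficient in $e$. Given a permutation $\tau\neq1$, choose $i$ with $\tau(i)\neq i$. For $z=\sum_\sigma p_\sigma\sigma$ we have
\begin{equation*}
z\,a_i-a_{\tau(i)}z=\sum_\sigma p_\sigma\,(a_{\sigma(i)}-a_{\tau(i)})\,\sigma .
\end{equation*}
This operation removes the term in $\tau$, creates no new term, and multiplies $p_1$ by a nonzero linear form. Starting from $e$ and treating each $\tau$ in turn, we obtain $p$.

Now let $A$ be free on infinitely many letters. For any algebra $C$, a nonzero ideal of $A\otimes C$ contains a nonzero pure tensor, by the following classical argument. Take a nonzero element $t=\sum_{i=1}^l u_i\otimes c_i$ of the ideal with $l$ minimal, and a new letter $z$. Then
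\begin{equation*}
(u_1z\otimes1)\,t-t\,(zu_1\otimes1)=\sum_{i\geq2}(u_1zu_i-u_izu_1)\otimes c_i
\end{equation*}
is shorter, and is nonzero if $l\geq 2$. Hence $l=1$. By induction on the number of factors, the nonzero ideal $\JJ_n(A)$ contains a nonzero tensor $v_1\otimes\dots\otimes v_n$. Take $g=v_1\cdots v_n$.
\end{proof}

For $h\geq1$, let $\fg_h\subset A$ be the ideal generated by the values of the nonzero polynomial
\begin{equation}\label{algebraicity}
\sum_{\sigma}\sgn(\sigma)\,a^{\sigma(0)}c_1a^{\sigma(1)}c_2\cdots c_h\,a^{\sigma(h)},
\end{equation}
where $\sigma$ runs over the permutations of $\{0,\dots,h\}$.

\begin{prop}\label{zub}
Let $\FF$ be a right $A\wr\sym_{h+1}$-module killed by the antisymmetrizer of $\sym_{h+1}$. If $f\in\FF$ is alternating under $\sym_h$ and $a\in A$, then
\begin{equation*}
f\prod_{i\leq h}(a_{h+1}-a_i)=0\qquad\text{and}\qquad f\,(1\otimes\dots\otimes1\otimes\fg_h)=0 .
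\end{equation*}
Moreover $\FF\,(A\otimes\fg_1\otimes\dots\otimes\fg_h)=0$.
\end{prop}
\begin{proof}
Write $\chi(t)=\prod_{i\leq h}(t-a_i)=\sum_j(-1)^j\varepsilon_jt^{h-j}$, and let $\tau_i$ be the transposition of $i$ and $h+1$. Each $f\varepsilon_j$ is alternating under $\sym_h$, so the hypothesis gives $f\varepsilon_j=\sum_if\varepsilon_j\tau_i$. Since $\tau_ia_{h+1}=a_i\tau_i$, we obtain
\begin{equation*}
f\chi(a_{h+1})=\sum_if\chi(a_i)\tau_i=0 .
\end{equation*}
This also holds for $fu_{h+1}$, for any $u\in A$. So, when a multiple of (\ref{algebraicity}) acts on $f$ in the last factor, we may replace $a^h$ by $\sum_{j\geq1}(-1)^{j-1}\varepsilon_ja^{h-j}$ in each monomial. Each resulting sum is alternating and has a repeated power of $a$, so it vanishes.

It follows that $\FF\,(1\otimes\dots\otimes 1\otimes\fg_h)$ is an $A\wr\sym_h$-module killed by the antisymmetrizer of $\sym_h$. The last assertion follows by induction, the case $h=0$ being trivial.
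\end{proof}

\subsection{Finitely generated algebras}

\begin{prop}\label{capelli}
A finitely generated Leibniz algebra $G$ of associative type satisfies the Capelli identities of some order.
\end{prop}
\begin{proof}
Let $V$ be a finite-dimensional generating subspace. The algebra $A=U(V)$ acts by left multiplications, and $G=AV$. Let $e\in k[\sym_n]$ be the central idempotent of a rectangle contained in no diagram of the operad of $G$. Consider the span of the maps $G^r\to G$ given by multilinear polynomials whose other variables are specialized in $G$. This is a right $A\wr\sym_r$-module. By the branching rule it is killed by $e$, hence by $\JJ_r=\JJ_r(A)$.

Take $p$ and $g$ as in Proposition \ref{wreath}. Let $d$ be the degree of $p$, and $\fn$ the graded ideal generated by the values of $g$. Let $B$ be a set of words given by Shirshov's theorem for $A/\fn$, and $\fb$ the ideal generated by the $b^d$ for $b\in B$. Then $A/(\fn+\fb)$ is finite-dimensional, so $A_\ell=\fn_\ell+\fb_\ell$ for some $\ell$.

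Let $\fa$ be the ideal generated by $\fn_\ell$. Then $A_{\geq\ell}\subset\fa+\fb$. Also, $\fa$ lies in the ideal generated by a finite number $c$ of values of $g$. By the pigeonhole principle, $\fa^{\otimes cn}\subset\JJ_{cn}$.

Call a homogeneous element of $A$ \emph{long} if its degree is at least $\ell$, and put $C=cn+n|B|$. We claim that $A^{\otimes r}/\JJ_r$ is spanned by pure tensors with fewer than $C$ long factors.

Take a tensor with at least $C$ long factors. We may assume that each of them lies in $\fa$ or is a word containing some $b^d$. If $cn$ of them lie in $\fa$, the tensor lies in $\JJ_r$. Otherwise $n$ of them contain the same $b^d$. The tensor is then a two-sided multiple of the lexicographically smallest monomial of $p$, evaluated on $b$ in these $n$ factors. Modulo $\JJ_r$, it is thus a combination of tensors with the same total degree and a lexicographically larger multidegree. This process terminates, which proves the claim.

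Consequently, the value of a polynomial multilinear in $r$ variables at $(u_1v_1,\dots,u_rv_r)$, with $u_i\in A$ and $v_i\in V$, is a combination of values in which more than $r-C$ arguments lie in $A_{<\ell}V$. If the polynomial is alternating in these variables and $r\geq C+\dim A_{<\ell}V$, all these values vanish.
\end{proof}

\section{Modules over the operad $\lie$}

\subsection{Marked modules}

A \emph{module} will mean a right $\lie$-module. It is a functor $M$ as above on which \emph{substitutions}, that is, morphisms $L(W)\to L(W')$, induce maps $M(W)\to M(W')$. Examples are $L$, $U$, the T-ideals $J\subset L$, the quotients $L/J$, and their tensor products.

\begin{defi}
An $s$-marked module is a module with a right action of $U^{\otimes s}$ compatible with substitutions. It is finitely generated if it is a quotient of a finite sum of modules $L^{\otimes a}\otimes U^{\otimes s}$.
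\end{defi}

The value $s=0$ is allowed. The next two sections prove the following result.

\begin{theo}\label{noeth}
Every bounded, finitely generated marked module is noetherian.
\end{theo}

Let $\partial M(W)$ be the part of $M(W\oplus ky)$ of degree one in $y$. The substitutions $y\mapsto u\cdot y$ give $\partial M$ one more mark than $M$. We have $\partial L\simeq U$, and $\partial U\simeq U\otimes U$ by the Poincar\'e--Birkhoff--Witt theorem. Hence $\partial$ preserves finite generation. It also preserves boundedness.

For a T-ideal $J\subset L$, substituting elements of $J$ for the new variables gives a map
\begin{equation}\label{subst}
\partial^jM\otimes_{U^{\otimes j}}J^{\otimes j}\longrightarrow M .
\end{equation}
We denote its image by $MJ^{[j]}$. These images form a decreasing filtration by marked submodules.

\subsection{Finitely many variables}

To prove Theorem \ref{noeth} we may assume that $k$ is algebraically closed, and we do so until the end of Section \ref{simple}. Fix a finite-dimensional space $V$ with a basis, whose elements are denoted by $x$, and write $M_V=M(V)$.

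Let $\dd$ be the Lie algebra spanned by the derivations of $L_V$ of positive degree. It acts on every $M_V$. All the spaces below are $\mathbb{N}$-graded, with finite-dimensional components. Their submodules and ideals are understood to be \emph{graded and stable under $\dd$}. The words ``noetherian'' and ``finitely generated module'' refer to the action of $\dd$ together with that of the algebra under consideration.

\begin{prop}\label{hilbert}
Let $T$ be a connected graded commutative algebra of finite type, on which $\dd$ acts by derivations. Let $C$ be a graded module, finite over $T$, with a compatible action of $\dd$. Let $X$ be a noetherian $\dd$-module. Then $Y=C\otimes X$ is noetherian over $T$ and $\dd$. For every submodule $K\subset Y$ and every ideal $\fc\subset T_+$, one has $K\cap Y\fc^n\subset K\fc$ for large $n$.
\end{prop}
\begin{proof}
Filter $Y$ by the subspaces $C_{\geq i}\otimes X$. This filtration is finite in each degree, so the passage to associated graded subspaces preserves strict inclusions. Since $\dd$ raises degrees, it acts on the associated graded space through $X$ alone. The ascending chain condition now follows from Hilbert's basis theorem for the module $X[t_1,\dots,t_m]$.

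The same applies to the Rees module $\bigoplus_nC\fc^n$ over $\bigoplus_n\fc^n$. Hence $\bigoplus_n(K\cap Y\fc^n)$ is finitely generated, which gives the second assertion.
\end{proof}

\section{Nilpotent extensions}

In this section $J\subset[L,L]$ is a T-ideal. We assume that $F=L/J$ is bounded and that all the $\dd$-modules $F_V^{\otimes a}$ are noetherian. Let $\XX$ be the class of subquotients of finite sums of these modules. It is closed under tensor products.

\subsection{Symmetric algebras}

Let $\Sigma=\Sym(F_V^{\oplus s})$. For $u\in U_V^{\oplus s}$ and $w\in F_V$, the element $u\cdot w$ lies in $F_V^{\oplus s}\subset\Sigma$. An \emph{$h$-minor} is an element
\begin{equation*}
\Delta(u|w)=\det(u_i\cdot w_j)_{1\leq i,j\leq h}.
\end{equation*}
The $h$-minors span a $\dd$-stable subspace. Call an ideal $\fa\subset\Sigma$ \emph{good} if $(\Sigma/\fa)\otimes X$ is noetherian for all $X\in\XX$.

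\begin{prop}\label{symm}
Every ideal of $\Sigma$ containing the $(h+1)$-minors is good.
\end{prop}
\begin{proof}
\emph{Step 1. A good ideal $\fa$ is generated by a $\dd$-submodule belonging to $\XX$.} We may assume that $\fa\subset\Sigma_+$. The Koszul complex shows that $\fa/\fa\Sigma_+=\Tor_1^\Sigma(\Sigma/\fa,k)$ is a subquotient of $(\Sigma/\fa)\otimes F_V^{\oplus s}$. It is therefore finitely generated over $\dd$. So $\fa$ is generated by $\fa\cap\Sym^{\leq m}(F_V^{\oplus s})$ for some $m$.

It follows that a product of good ideals $\fa$ and $\fb$ is good. Indeed $\fa/\fa\fb$ is a quotient of $(\Sigma/\fb)\otimes X$ for some $X\in\XX$.

\smallskip
\emph{Step 2.} Call a proper ideal $\fp$ \emph{$\dd$-prime} if $\fb_1\fb_2\subset\fp$ implies $\fb_1\subset\fp$ or $\fb_2\subset\fp$, for stable ideals $\fb_1,\fb_2$. In the manner of Cohen's theorem, we show that \emph{$\fa$ is good if all the $\dd$-primes containing it are good}.

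First, every noetherian module $Q$ over $\Sigma/\fa$ is killed by a good ideal. If not, pass to a quotient, so that the assertion fails for $Q$ and holds for all its proper quotients. The annihilator of $Q$ is not good, hence not $\dd$-prime. So there are ideals with $Q\fb_1\neq0$, $Q\fb_2\neq0$ and $Q\fb_1\fb_2=0$. Each $Q/Q\fb_i$ is killed by a good ideal, and the product of these two ideals kills $Q$. This is a contradiction.

Now suppose that $(\Sigma/\fa)\otimes X$ is not noetherian. By Zorn's lemma it has a submodule $K$ that is maximal among those not finitely generated. The quotient by $K$ is noetherian, so $K$ contains the image of $\fb\otimes X$ for some good $\fb$. This image is finitely generated by Step 1, and the quotient by it is noetherian. So $K$ is finitely generated, again a contradiction.

\smallskip
\emph{Step 3.} We argue by induction on $h$. For $h=0$ the minors generate $\Sigma_+$, which is good. Let $h\geq1$. By Step 2 it suffices to treat $A=\Sigma/\fp$, where $\fp$ is $\dd$-prime and contains the $(h+1)$-minors. Let $\fc\subset A$ be generated by the $h$-minors. By induction we may assume that $\fc\neq0$. The annihilator of $\fc$ is a stable ideal, so it is zero.

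We construct an algebra $T\supset A$ as in Proposition \ref{hilbert} of which $\fc$ is an ideal. Let $R$ be the algebra spanned by the homogeneous $A$-linear endomorphisms of $\fc$. It contains $A$, it has $\fc$ as an ideal, and $\dd$ acts on it by commutators. It is commutative, because $\varphi\psi(c)\,c'=\varphi(c)\psi(c')=\psi\varphi(c)\,c'$ for $c,c'\in\fc$.

In $A$ we have
\begin{equation*}
\Delta(u|w)\,\Delta(u'|w')=\Delta(u|w')\,\Delta(u'|w).
\end{equation*}
Indeed, this holds for matrices of rank at most $h$, and generic determinantal ideals are prime. For $z\in U_V$ we also have $\Delta(u|z\cdot w)=\Delta(uz|w)$, where $z$ acts on all the entries. Together these give
\begin{equation}\label{swap}
\Delta(u|z\cdot w)\,\Delta(u'|w')=\Delta(u|w)\,\Delta(u'|z\cdot w').
\end{equation}
As $\fc$ has zero annihilator, (\ref{swap}) shows that $\Delta(u|w)\mapsto\Delta(u|z\cdot w)$ defines an $A$-linear endomorphism of $\fc$. For a nonempty word $b$, take $z=1+tb$ and let $\varepsilon_j(b)\in R$ be the coefficient of $t^j$.

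Apply Proposition \ref{zub} to the span of the maps $(w_1,\dots,w_{h+1})\mapsto\prod_i(u_i\cdot w_i)\in A$. Using once more that $\fc$ has zero annihilator, we obtain in $R$
\begin{equation*}
\sum_j(-1)^j\varepsilon_j(b)\,(ub^{h-j}\cdot w)=0,\qquad u\,\fg_h\cdot w=0 .
\end{equation*}
Let $B$ be a set of words given by Shirshov's theorem for $U_V/\fg_h$. Let $T'\subset R$ be generated by $A$ and the $\varepsilon_j(b)$ for $b\in B$. Since $F_V=U_V\cdot V$, these relations show that $T'$ is an algebra of finite type. Its ideal $\fc$ is thus a finite $T'$-module, and so is $R\subset\operatorname{End}_{T'}(\fc)$. The algebra $T=k\oplus R_{>0}$ has the required properties.

Finally, let $K\subset A\otimes X$ be a submodule. By Proposition \ref{hilbert}, there is a finitely generated submodule $K_0\subset K$ with $K_0T=KT$. For large $n$,
\begin{equation*}
K\cap(\fc^n\otimes X)\subset KT\fc=K_0\fc\subset K_0 .
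\end{equation*}
By induction and Step 1, $(A/\fc^n)\otimes X$ is noetherian. Hence $K$ is finitely generated.
\end{proof}

\subsection{Relation modules}

Let $\bar U$ be the enveloping algebra of $F$, and $N=J/[J,J]$, which is a left $\bar U$-module. An element $n\in J_V$ can be written $\sum_xn_xx$ in $U_V$. The Fox derivatives $n_x$ give the classical exact sequence
\begin{equation}\label{magnus}
0\to N_V\to\bar U_V\otimes V\to\bar U_V\to k\to0 .
\end{equation}
If a derivation $\theta$ has its values in $J_V$, it kills $F_V$ and $\bar U_V$, and it acts on $N_V$ by $\theta(n)=\sum_xn_x\cdot\theta(x)$.

\begin{prop}\label{relation}
Let $E$ be a bounded $(s+j)$-marked module that is a quotient of a finite sum of modules $F^{\otimes a}\otimes\bar U^{\otimes(s+j)}$. Then $Q=(E\otimes_{\bar U^{\otimes j}}N^{\otimes j})_V$ is noetherian over $\bar U_V^{\otimes s}$ and $\dd$.
\end{prop}
\begin{proof}
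We use induction on $j$, for all $s$ at once.

Let $j=0$, and let $E$ have height at most $h$. For the Poincar\'e--Birkhoff--Witt filtration, $\operatorname{gr}E$ is a module over $\Sym(F^{\oplus s})$ of the same height. The product of one of its elements by an $(h+1)$-minor is obtained by substitution from an element alternating in $h+1$ variables, so it is zero. Thus $\operatorname{gr}E_V$ is noetherian by Proposition \ref{symm}, and so is $E_V$.

Let $j\geq1$. Define $Y_i$ like $Q$, but omit the $i$-th factor $N$. This leaves one more mark, which we call distinguished. Put $Y=\bigoplus_{i=1}^jY_i$, which is noetherian by induction. Since $Y_i\otimes_{\bar U_V}N_V=Q$ for each $i$, we have the diagonal map and the sum map
\begin{equation*}
Q\xrightarrow{\ \delta\ }Y\otimes_{\bar U_V}N_V\xrightarrow{\ \rho\ }Q,\qquad \rho\delta=j\,\mathrm{Id}.
\end{equation*}
For $t\in Q$, let $\sum_xt_x\otimes x$ be the image of $\delta(t)$ in $Y\otimes V$. The derivation that sends $x$ to $n\in J_V$ and the other basis elements to $0$ sends $t$ to $\rho(t_x\otimes n)$.

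Given a submodule $K\subset Q$, let $K^\flat\subset Y$ be the submodule generated by the $t_x$ for $t\in K$. The elements $y$ such that $\rho(y\otimes N_V)\subset K$ form a submodule containing these $t_x$. Therefore
\begin{equation*}
\rho(K^\flat\otimes N_V)\subset K .
\end{equation*}
Choose a finitely generated $K_0\subset K$ with $K_0^\flat=K^\flat$, and put $\bar Y=Y/K^\flat$. Then $\rho$ induces a map $\bar Y\otimes_{\bar U_V}N_V\to Q/K_0$. For $t\in K$, the class of $\delta(t)$ lies in
\begin{equation*}
\ker\big(\bar Y\otimes_{\bar U_V}N_V\to\bar Y\otimes V\big)=H_2(F_V,\bar Y).
\end{equation*}
This equality comes from (\ref{magnus}), and by naturality it respects $\dd$ and the $s$ other marks. As $t=\rho\delta(t)/j$, the module $K/K_0$ is a subquotient of $H_2(F_V,\bar Y)$.

Let the distinguished mark act diagonally on $Y\otimes\Lambda^2F_V$. This module is noetherian by the induction hypothesis, applied to $E\otimes\Lambda^2F$ with one mark acting diagonally. That hypothesis applies because the diagonal module $\bar U\otimes\Lambda^2F$ is generated by $1\otimes\Lambda^2F$. By the Chevalley--Eilenberg complex, $H_2(F_V,\bar Y)$ is a subquotient of $Y\otimes\Lambda^2F_V$ on which the distinguished mark acts trivially. It is therefore noetherian over $\bar U_V^{\otimes s}$ and $\dd$. Hence $K$ is finitely generated.
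\end{proof}

\begin{prop}\label{nilp}
Let $M$ be a bounded, finitely generated $s$-marked module such that $(MJ^{[n]})_V=0$ for some $n$. Then $M_V$ is noetherian.
\end{prop}
\begin{proof}
The module $E=\partial^jM/(\partial^jM)J^{[1]}$ satisfies the hypotheses of Proposition \ref{relation}. By (\ref{subst}), $MJ^{[j]}/MJ^{[j+1]}$ is a quotient of $E\otimes_{\bar U^{\otimes j}}N^{\otimes j}$.
\end{proof}

\section{Simple algebras}\label{simple}

\subsection{Levels}

\begin{defi}
A T-ideal $J\subset[L,L]$ has level at most $q$ if the following conditions hold.
\begin{enumerate}
\item The quotient $L/J$ is bounded.
\item The values in $U$ of some nonzero associative polynomial map $L$ into $J$.
\item Every finite-dimensional simple Lie algebra on which $J$ vanishes has dimension at most $q$.
\end{enumerate}
\end{defi}

The second condition implies the third for some $q$, since the adjoint operators of a simple algebra $S$ generate $\operatorname{End}(S)$. If $J$ and $J'$ have level at most $q$, so does $J\cap J'$. For the third condition, note that if $[J,J']$ vanishes on a simple algebra, then so does $J$ or $J'$.

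For $q\geq1$, let $J_q$ consist of the elements of $[L,L]$ that vanish on all simple algebras of dimension at most $q$. It has level at most $q$, by the Amitsur--Levitzki theorem.

\begin{prop}\label{radical}
If $J$ has level at most $q$, the image of $(J_q)_V$ in $(L/J)_V$ is nilpotent.
\end{prop}
\begin{proof}
The adjoint operators of $(L/J)_V$ generate a PI-algebra of finite type. The simple modules of such an algebra are finite-dimensional, and its Jacobson radical is nilpotent by the Razmyslov--Kemer--Braun theorem \cite{BKR}. On a simple module, $(L/J)_V$ acts through a reductive quotient, whose simple factors have dimension at most $q$. So $(J_q)_V$ acts through the radical.
\end{proof}

\subsection{Tensor powers}

\begin{prop}\label{tensor}
If $J$ has level at most $q$, all the $\dd$-modules $(L/J)_V^{\otimes a}$ are noetherian.
\end{prop}
\begin{proof}
We use induction on $q$. It suffices to treat $J=J_q$. Indeed, by Proposition \ref{radical} the general case then follows from Proposition \ref{nilp}, applied to the ideal $J_q$ and the module $(L/J)^{\otimes a}$. For $q=1$ we have $(L/J_1)_V=V$. If there is no simple algebra of dimension $q>1$, then $J_q=J_{q-1}$.

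Otherwise, let $I$ be the ideal of identities common to the finitely many simple algebras $S$ of dimension $q$, and put $F=(L/I)_V$. Let $\XX'$ be the class of subquotients of finite sums of modules $(L/J')_V^{\otimes a}$, where $J'$ has level at most $q-1$. This class is closed under tensor products and consists of noetherian modules. Since $(L/J_q)_V$ embeds in $F\oplus(L/J_{q-1})_V$, it is enough to prove that
\begin{equation*}
Q=F^{\otimes m}\otimes X\quad\text{is noetherian for all }m\geq0\text{ and }X\in\XX' .
\end{equation*}
We do so by a second induction, on $m$. Let $m\geq1$.

\smallskip
\emph{Traces.} Let $\mathcal{O}$ be the ring of polynomial functions on the disjoint union of the spaces $\operatorname{Hom}(V,S)$. After a choice of bases, evaluation embeds $F$ in $\mathcal{O}^q$. The Lie algebra $\dd$ acts on $\mathcal{O}$ by vector fields, compatibly with its action on $F$. Let $A\subset M_q(\mathcal{O})$ be the $k$-algebra generated by the $\operatorname{ad}x$, and $T\subset\mathcal{O}$ the $k$-algebra generated by the traces of the elements of $A$.

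We need two classical facts \cite{procesi,razmyslov,BKR}. First, $T$ is of finite type and $TA$ is a finite $T$-module. Second, there is a multilinear associative polynomial $\gamma$ that takes scalar values on $M_q(k)$, not all zero, vanishes on smaller matrix algebras, and satisfies
\begin{equation*}
q\tr(a)\,\gamma(c_1,c_2,\dots)=\sum_{i\leq q^2}\gamma(c_1,\dots,ac_i,\dots)
\end{equation*}
on $M_q(k)$. The values of $\gamma$ on $A$ therefore span a stable ideal $\fz\subset T_+$, which is contained in $A$.

Let $\Gamma\subset U$ be the ideal generated by the values of $\gamma$. The image of $(\Gamma^n\cdot L)_V$ in $F$ is $\fz^nF$. The T-ideal $I+\Gamma^n\cdot L$ has level at most $q-1$, so
\begin{equation}\label{small}
F/\fz^nF\in\XX'\quad\text{for all }n\geq 1 .
\end{equation}
Suppose that $X$ comes from the T-ideal $J'$. Since $\Gamma\cdot L\subset J_{q-1}$, Proposition \ref{radical} gives an integer $\nu$ such that all brackets of $\nu$ elements of $(\Gamma\cdot L)_V$ lie in $J'_V$. The images of these brackets in $F$ span a space containing $\fz^{2\nu}F$, because $\fz$ consists of scalars of positive degree lying in $A$. Put $\fc=\fz^{2\nu}$. Then every element of $\fc F$ lifts to $J'_V$.

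\smallskip
\emph{Derivatives.} An element $w\in F$ is a polynomial map. Its differential with respect to $x$ is a matrix $w_x\in A$. Let
\begin{equation*}
Y=\bigoplus_{i=1}^mF^{\otimes(i-1)}\otimes TA\otimes F^{\otimes(m-i)}\otimes X ,
\end{equation*}
with $T$ acting on the factor $TA$. By induction on $m$, Proposition \ref{hilbert} applies to $Y$.

For $t\in Q$, define $t_x\in Y$ by differentiating each factor $F$ in turn. Applying a matrix to a vector gives a $\dd$-equivariant map
\begin{equation*}
\rho:Y\otimes_TTF\longrightarrow(TF)^{\otimes m}\otimes X .
\end{equation*}
Let $w\in\fc F$. Consider the derivation that sends $x$ to a lift of $w$ in $J'_V$ and the other basis elements to $0$. It kills $X$, so it sends $t$ to $\rho(t_x\otimes w)$.

Let $K\subset Q$ be a submodule, and let $K^\flat\subset Y$ be generated over $T$ and $\dd$ by the $t_x$ for $t\in K$. The elements $y$ such that $\rho(y\otimes\fc F)\subset K$ form a submodule containing these $t_x$. So $\rho(K^\flat\otimes\fc F)\subset K$. By Proposition \ref{hilbert}, we can choose a finitely generated $K_0\subset K$ and an integer $n$ such that
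\begin{equation*}
K_0^\flat=K^\flat,\qquad K^\flat\cap Y\fc^n\subset K^\flat\fc .
\end{equation*}

\emph{Euler's formula.} Put $Q'=(\fc^{n+1}F)^{\otimes m}\otimes X$. For $c\in\fc$ and $w\in F$ we have $cw\in F$, so the matrix $w\,\partial_xc=(cw)_x-c\,w_x$ lies in $TA$. By the product rule, the differentials of the elements of $\fc^{n+1}F$ lie in $\fc^nTA$. Hence, for $t\in K\cap Q'$,
\begin{equation*}
t_x\in K^\flat\cap Y\fc^n\subset K_0^\flat\fc .
\end{equation*}
Let $H$ be the operator that multiplies a homogeneous tensor of $Q$ by the sum of the degrees of its $m$ factors in $F$. For $t\in K\cap Q'$, Euler's formula gives
\begin{equation*}
Ht=\sum_x\rho(t_x\otimes x)\in\rho(K_0^\flat\otimes\fc F)\subset K_0 .
\end{equation*}
The operator $H$ is injective, preserves $Q'$ and preserves the total degree. It thus embeds $K\cap Q'$ in its subspace $K_0\cap Q'$. These two spaces are finite-dimensional in each degree, so they are equal.

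It remains to see that $Q/Q'$ is noetherian. It has a finite filtration whose quotients are subquotients of $F^{\otimes(m-1)}\otimes(F/\fc^{n+1}F)\otimes X$. We conclude by (\ref{small}) and the induction on $m$.
\end{proof}

\subsection{Proof of Theorem \ref{noeth}}

Let $M$ be finitely generated, of height at most $h$, with $h\geq 1$. Let $C\subset L$ be the T-ideal generated by the Lie polynomials alternating in $h+1$ variables. Put
\begin{equation*}
\fg=\fg_1\cap\dots\cap\fg_h\subset U,\qquad J=\fg\cdot L+C .
\end{equation*}
Then $J\subset[L,L]$ has finite level. Substituting an element of $C$ in an element of $\partial M$ gives zero. By Proposition \ref{zub}, $\fg^{\otimes(h+1)}$ kills $\partial^{h+1}M$. Hence $MJ^{[h+1]}=0$.

By Propositions \ref{tensor} and \ref{nilp}, $M_V$ is noetherian. For $\dim V=h$, a subfunctor of $M$ is determined by its value on $V$. So $M$ is noetherian.\hfill$\square$

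\section{Identities}

\subsection{Lie algebras and their representations}

\begin{prop}\label{lie}
A T-ideal $J\subset L$ such that $F=L/J$ is bounded is finitely generated.
\end{prop}
\begin{proof}
We may assume that $J\neq L$, so that $J\subset[L,L]$. By Hopf's formula, $J/[J,L]=H_2(F,k)$. This is a subquotient of $\Lambda^2F$, so it is a finitely generated module by Theorem \ref{noeth}. Lifts of its generators generate the T-ideal $J$, by induction on the degree.
\end{proof}

\begin{prop}\label{weak}
Let $F=L/J$ be bounded, with enveloping algebra $\bar U$. Let $\fa\subset\bar U$ be a right ideal stable under substitutions, such that $E=\bar U/\fa$ is bounded. Then $\fa$ is a finitely generated marked module, and $\fa\otimes_{\bar U}F$ is a noetherian module.
\end{prop}
\begin{proof}
The case $\fa=\bar U$ is clear. Otherwise
\begin{equation*}
\fa/\fa F=H_1(F,E),\qquad \ker(\fa\otimes_{\bar U}F\to F)=\Tor_1^{\bar U}(E,F)=H_1(F,E\otimes F).
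\end{equation*}
These are subquotients of $E\otimes F$ and $E\otimes F\otimes F$. For the diagonal action, the latter are bounded and finitely generated $1$-marked modules. The mark acts trivially on homology, so both homology modules are noetherian as unmarked modules. Since $F$ is noetherian too, the two assertions follow.
\end{proof}

\begin{rema}
Let $\fa\subset U$ be the ideal of identities of a representation of a Lie algebra, and suppose that $U/\fa$ is bounded. Applying the last two propositions with $J=\fa\cap[L,L]$, we see that $\fa$ has a finite basis. This covers every representation of a finite-dimensional Lie algebra.
\end{rema}

\subsection{Leibniz algebras}

\begin{prop}\label{leibniz}
A T-ideal $I$ of the free Leibniz algebra whose quotient $P$ is bounded is finitely generated.
\end{prop}
\begin{proof}
Let $J(W)$ be the set of $w\in[L(W),L(W)]$ such that $w\otimes y\in I$, where $y$ is a new variable. This is a T-ideal of $L$. The quotient $F(W)=L(W)/J(W)$ embeds in $W\oplus\partial P(W)$, so $F$ is bounded. By Proposition \ref{lie}, finitely many of the identities $w\otimes y$ imply the others.

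We may therefore replace $I$ by its image in $\LL(W)=\bar U(W)\otimes W$. Let $Z$ be the kernel of the map $\pi:\LL\to F$. A substitution $x\mapsto w_x$ of $\LL$ sends $u\otimes x$ to $\varphi(u)w_x$, where $\varphi$ is the Lie substitution $x\mapsto\pi(w_x)$.

Let $I^\flat(W)$ be the set of $u\in\bar U(W)$ for which $I(W\oplus ky)$ contains an element
\begin{equation}\label{root}
u\otimes y+\sum_xu'_x\otimes x ,
\end{equation}
where $x$ runs over a basis of $W$ and each $u'_x$ has degree one in $y$. This is a right ideal stable under substitutions. The functor $\bar U/I^\flat$ is a quotient of $\partial P$, so it is bounded. By Proposition \ref{weak}, there is a finitely generated T-ideal $I_0\subset I$ with $I_0^\flat=I^\flat$.

Substituting an element of $Z$ for $y$ in (\ref{root}) kills the $u'_x$. Hence $I^\flat Z\subset I_0$. On the other hand, the substitutions $x\mapsto x+y$ show that $I(W)\subset I^\flat(W)\otimes W$. Therefore
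\begin{equation*}
I/I^\flat Z\ \subset\ (I^\flat\otimes_{\bar U}\LL)/I^\flat Z=I^\flat\otimes_{\bar U}F .
\end{equation*}
On the right-hand side, a substitution of $\LL$ acts through the corresponding Lie substitution. This module is noetherian by Proposition \ref{weak}. So $I$ is generated by $I_0$ and finitely many further elements.
\end{proof}

Theorem \ref{main} follows from Propositions \ref{capelli}, \ref{lie} and \ref{leibniz}, since a Lie algebra is a Leibniz algebra and boundedness passes to subvarieties.

\begin{rema}
In any variety of Leibniz or Lie algebras of associative type, the free algebras of finite rank thus satisfy the ascending chain condition on fully invariant ideals.
\end{rema}

\begin{rema}
Suppose that the largest Lie quotient of a Leibniz algebra has finite dimension $d$. A monomial with two arguments in the kernel of this quotient vanishes. So the operad of the algebra has height at most $d+1$, and Proposition \ref{leibniz} applies, whether or not the algebra is finitely generated.
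\end{rema}

\section{Summary}

The table indicates, in characteristic zero, whether all the algebras of a given class have a finite basis of identities.

\begin{center}
\begin{tabular}{|l|p{2.8cm}|p{3.2cm}|p{2cm}|}
\hline
 & finite-dimensional & finitely generated, of associative type & arbitrary\\
\hline
$\prelie$ & no \cite{IU} & no & no\\
\hline
$\as$ & yes & yes & yes \cite{kemer}\\
\hline
$\lie$ & yes \cite{iltyakov} & yes (Theorem \ref{main}) & open\\
\hline
$\leib$ & yes (Theorem \ref{main}) & yes (Theorem \ref{main}) & open\\
\hline
\end{tabular}
\end{center}

We do not know whether finite generation can be dropped from Theorem \ref{main}. The natural approach replaces $V$ by a superspace. Semisimple Lie superalgebras need not be products of simple ones, however, and the proof of Proposition \ref{tensor} does not cover them.

\end{document}
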